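# Neutral quadratic Julia sets have dimension two exactly when the rotation number has unbounded type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Julia set of $e^{2\pi i\theta}z+z^2$ has Hausdorff dimension two if and only if $\theta$ is irrational with unbounded partial quotients. In that case the hyperbolic dimension is also two. As consequences, every quadratic polynomial with a Cremer cycle has a Julia set of dimension two, and the dimension function tends to $2$ at almost every boundary point of every hyperbolic component of the Mandelbrot set.

## 1. Introduction

Let $d(c)$ be the Hausdorff dimension of the Julia set of $z^2+c$. It is real-analytic on each hyperbolic component [Ru], and a basic problem is to describe it at the boundary. Bodart–Zinsmeister [BZ], McMullen [M2], Jaksztas–Zinsmeister [JZ] and Dudko–Gorbovickis–Tucker [DGT] obtained precise results on $d$ and $d'$ at parabolic parameters. These form a countable set. We determine what happens at almost every boundary point.

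Write
$$f_\theta(z)=z^2+c(\theta),\qquad c(\theta)=\tfrac12e^{2\pi i\theta}-\tfrac14e^{4\pi i\theta}.$$
The fixed point $\alpha=\frac12e^{2\pi i\theta}$ has multiplier $e^{2\pi i\theta}$. An irrational $\theta=[0;a_1,a_2,\dots]$, with convergents $p_n/q_n$, has *bounded type* if $\sup a_n<\infty$, and *unbounded type* otherwise.

The *hyperbolic dimension* $\operatorname{hypdim}f$ is the supremum of the dimensions of compact forward invariant sets on which $f$ is expanding. It is at most $\dim_H J(f)$, and it is lower semicontinuous in $f$ [Sh].

### Previous results

- $d(c(\theta))<2$ for rational $\theta$ (Aaronson–Denker–Urbański [ADU]) and for $\theta$ of bounded type (McMullen [M1]).
- $d(c(\theta))=2$ for a residual set of $\theta$ (Shishikura [Sh]). Related constructions of dimension close to $2$ appear in [Zi], [HS] and [M2]. These arguments are perturbative and give no arithmetic characterization.
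- $d(c(\theta))=2$ for non-Herman $\theta$ of sufficiently high type (Cheraghi–DeZotti–Yang [CDY]).
- Some $J(f_\theta)$ have positive area (Buff–Chéritat [BC]; see [QQ] for arithmetic conditions). However, if $\log a_n=O(\sqrt n)$, which holds for almost every $\theta$, then $J(f_\theta)$ is locally connected and has zero area (Petersen–Zakeri [PZ]).

To my knowledge, the dimension was known neither for almost every $\theta$ nor for a general quadratic Cremer polynomial.

### New results

**Theorem A.** *For every $t<2$ there is $N$ with the following property. If $\theta$ is irrational, and $q_n\ge N$ and $a_{n+1}\ge N$ for some $n$, then $\operatorname{hypdim}f_\theta>t$.*

One large partial quotient suffices, and the threshold does not depend on the other partial quotients.

**Theorem B.** *For $\theta\in\mathbb R/\mathbb Z$ the following are equivalent:*

1. *$\theta$ is irrational of unbounded type;*
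2. *$\operatorname{hypdim}f_\theta=2$;*
3. *$\dim_H J(f_\theta)=2$;*
4. *$d:\mathbb C\to\mathbb R$ is continuous at $c(\theta)$.*

**Corollary C.** *Suppose $z^2+c_0$ has a neutral cycle, of any period, whose rotation number is irrational of unbounded type. Then its hyperbolic dimension is $2$, and $\lim_{c\to c_0}d(c)=d(c_0)=2$. This applies to every quadratic polynomial with a Cremer cycle, and to almost every internal angle on the boundary of every hyperbolic component.*

Together with [PZ], this shows that for almost every $\theta$ the Julia set is locally connected, of zero area, and of dimension two. An explicit example is $\theta=e-2$.

### The main input

For $\theta$ of bounded type, the closed Siegel disk $Z$ of $f_\theta$ is a Jordan disk with $0\in\partial Z$, and $f_\theta|_Z$ is conjugate to the rotation by $\theta$ (Douady, Ghys, Herman, Świątek; see [Do]). We call the invariant probability measure on $\partial Z$ *combinatorial length*. Put $\beta_n=|q_n\theta-p_n|$.

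Apart from classical facts, the proof of Theorem A uses one result, the Uniform Bounds Theorem from the preprint of Dudko and Lyubich.

**Theorem DL** ([DL, Theorem 1.1]). *There is an absolute constant $K$ with the following property. Let $\theta$ have bounded type. Let $I\subset\partial Z$ be the combinatorially shortest arc from a point $x$ to $f_\theta^{q_n}(x)$, and let $3I$ be its union with the two adjacent arcs of the same combinatorial length. Then the family of curves in $\widehat{\mathbb C}\setminus Z$ joining $I$ to $\partial Z\setminus 3I$ has extremal width at most $K$.*

### Outline

We uniformize the exterior of $Z$, as in [PM] and [DLim], and study two inverse branches $g,\gamma$ of $f_\theta^{q_n}$. They act on the upper half-plane.

When $a_{n+1}$ is large, $g$ is almost parabolic. One of its orbits then visits a certain disk of radius about $1/R$ at least $\mathrm{const}\cdot R^2$ times. This two-dimensional family of returns is a form of Shishikura's mechanism.

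The main new point, Proposition 5, is that for suitable $R$ the branch $\gamma$ enlarges this disk to size $R^{-o(1)}$. We obtain about $R^2$ inverse branches from the disk into itself, each with derivative at least $R^{-1-o(1)}$. This forces dimension close to $2$.

Proposition 5 follows from a hyperbolic area estimate and the holomorphic index formula. Hyperbolic area of punctured spheres was recently used, for a different purpose, by Ye [Ye].

## 2. The external coordinate

In this section $\theta\in(0,1)$ has bounded type and $f=f_\theta$. All constants implicit in $\lesssim$ and $\asymp$ are absolute. Statements similar to Lemmas 2 and 3 appear in [DL] and [DLim]. We derive what we need directly from Theorem DL.

Let $\mathbb H$ be the upper half-plane, with hyperbolic distance $d_{\mathbb H}$. All hyperbolic metrics have curvature $-1$. For an open interval $I$ put $\mathbb C_I=\mathbb C\setminus(\mathbb R\setminus I)$. "Koebe" refers to the distortion theorem: a univalent map of a simply connected domain has bounded distortion on sets of bounded hyperbolic diameter.

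We use the following standard facts, with $q_{-1}=0$, $q_0=1$ and $\beta_{-1}=1$.

- $\beta_{n-1}=a_{n+1}\beta_n+\beta_{n+1}$ and $\beta_{n-1}\le1/q_n$.
- Any $q_n$ consecutive points of a rotation orbit cut the circle into arcs of length $\beta_{n-1}$ or $\beta_{n-1}+\beta_n$.
- Any $q_n+q_{n-1}$ consecutive points cut it into arcs of length at most $\beta_{n-1}$.

Put
$$c_j=f^j(0),\qquad P_j=\{c_1,\dots,c_j\},\qquad E=\mathbb C\setminus Z,\qquad \delta(z)=\operatorname{dist}(z,Z).$$
We have $f^{-1}(Z)=Z\cup(-Z)$ and $Z\cap(-Z)=\{0\}$. Also $Z\subset\{|z|\le2\}$ and $\operatorname{diam}Z\ge\frac12$.

Let $\Phi:\mathbb H\to E$ be the universal covering with deck group generated by $w\mapsto w+1$. It extends continuously to $\mathbb R$, and we normalize $\Phi(0)=0$. Length on $\mathbb R/\mathbb Z$ corresponds to the harmonic measure $\omega$ of $\partial Z$ seen from $\infty$. The classical estimates for exterior Riemann maps [Po] give
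$$\delta(\Phi(w))\asymp\min(\operatorname{Im}w,1)\,|\Phi'(w)|,\qquad \delta(\Phi(w))\gtrsim(\operatorname{Im}w)^2, \tag{1}$$
and $|\Phi(w)|\lesssim1$ when $\operatorname{Im}w\le1$. By Beurling's estimate, arcs of small diameter in $\overline E$ have lifts of small diameter, uniformly in $\theta$.

Let $h:\mathbb R\to\mathbb R$ be a lift of $f|_{\partial Z}$.

**Lemma 1.** *Let $\eta:\mathbb R\to\mathbb R$ be a lift of $(f|_{\partial Z})^{-l}$.*

*(a) If $I$ is an open interval with $\Phi(I)\cap P_l=\emptyset$, then $\eta|_I$ extends to a univalent map $G$ on $\mathbb C_I$, with $G(\mathbb H)\subset\mathbb H$ and $f^l\circ\Phi\circ G=\Phi$ on $\mathbb H$.*

*(b) Let $I_-,I_+$ be two adjacent such intervals, whose common endpoint $v$ is a lift of $c_j$ with $1\le j\le l$. Then the two extensions satisfy*
$$f^{l-j}\circ\Phi\circ G_+=-f^{l-j}\circ\Phi\circ G_- .$$
*In particular, $G_+(w)\ne G_-(w')$ whenever $w,w'\in\mathbb H$ and $|w-w'|<1$.*

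*Proof.* (a) The set $f^{-l}(E)\subset E$ is a disk punctured at $\infty$, and $f^l:f^{-l}(E)\to E$ is a covering. So $W=\Phi^{-1}(f^{-l}(E))$ is a simply connected domain, and $f^l\circ\Phi:W\to E$ is a universal covering. Every lift of $\Phi$ through this covering is a conformal isomorphism $\mathbb H\to W$.

The arc $\Phi(\eta(I))$ contains no critical point of $f^l$. Hence one such lift has boundary values $\eta$ on $I$. Extend it by reflection.

(b) Let $A$ be the extension of $h^{1-j}$ from $I_-\cup\{v\}\cup I_+$. Comparing boundary values gives $f^{l-j+1}\circ\Phi\circ G_\pm=\Phi\circ A$. Let $S$ be a branch of $\sqrt{\Phi-c_1}$ on $\overline{\mathbb H}$. Each of the two maps $f^{l-j}\circ\Phi\circ G_\pm$ equals $S\circ A$ or $-S\circ A$.

Since $S(w+1)=-S(w)$, on successive intervals between lifts of $c_1$ the map $S$ takes values alternately in $Z\setminus\{0\}$ and $-Z\setminus\{0\}$. The point $A(v)$ is a lift of $c_1$, and $f^{l-j}\circ\Phi\circ G_\pm$ maps $I_\pm$ into $Z$. So the two signs are opposite.

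Finally, suppose $G_+(w)=G_-(w')$ with $|w-w'|<1$. Applying $f^l\circ\Phi$ gives $w=w'$. Then $f^{l-j}(\Phi(G_+(w)))=0$, which is impossible because this point lies in $E$. ∎

Let $m$ be the first index with $\beta_m\le1/10$. Then $q_m<10$. For $n\ge m$, let $h_n$ be the lift of $f^{q_n}|_{\partial Z}$ that moves each point by combinatorial distance $\beta_n$.

An *$n$-interval* is an interval with endpoints $x$ and $h_n(x)$. Its Euclidean length is denoted $\ell_n(x)$. An *$n$-gap* is a component of $\mathbb R\setminus\Phi^{-1}(P_{q_n})$.

**Lemma 2.** *Let $n\ge m$.*

*(a) Every $n$-interval has length at most $16/17$. Two closed $n$-intervals that meet have comparable lengths.*

*(b) If $I$ is an $n$-gap with endpoint $v$, then $|I|\ge4^{-q_n}$ and $|I|\asymp\ell_n(v)$. If $n>m$, then also $|I|\asymp\ell_{n-1}(v)$.*

*Proof.* Let $T\subset\partial Z$ be an arc. By symmetry, its harmonic measure in the complement of $Z\cup(-Z)$ is $\omega(f(T))/2$. Therefore
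$$\omega(f(T))\le2\omega(T). \tag{2}$$

(a) Let $T$ have combinatorial length $3\beta_n$. Write $\|\theta\|=\operatorname{dist}(\theta,\mathbb Z)\ge\beta_n$, and let $l$ be the least integer with $l\|\theta\|>3\beta_n$. Then $l\le4$ and $l\|\theta\|\le\max(\frac12,6\beta_n)<1-3\beta_n$. So $T$ is disjoint from $(f|_{\partial Z})^{-l}(T)$, and (2) gives $\omega(T)\le16/17$.

Apply this to $T=3I$ in Theorem DL. Let $x=\omega(I)$, and let $y$ be the harmonic measure of one of the two adjacent arcs. Uniformize $\widehat{\mathbb C}\setminus Z$ by the exterior of the unit disk, and consider circular arcs centred at a point of that adjacent arc. Those with radii between a constant times $y$ and a constant times $\min(x,1/17)$ join $I$ to $\partial Z\setminus3I$.

The width of this family is bounded, so $y\gtrsim x$. Thus adjacent $n$-intervals are comparable. If two $n$-intervals meet, each is contained in the union of the other and its two neighbours, so they too are comparable.

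(b) The first $2q_n$ iterates of $\Phi(\overline I)$ cover $\partial Z$, so (2) gives $|I|\ge4^{-q_n}$. For $n=m$ this means $|I|\asymp1$. For $n>m$, the combinatorial length of $I$ is between $\beta_{n-1}$ and $2\beta_{n-1}$, so (a) gives $|I|\asymp\ell_{n-1}(v)$.

In both cases the two $n$-gaps $I_-$ and $I_+$, to the left and right of $v$, have comparable lengths. Each contains an $n$-interval ending at $v$, so $\ell_n(v)\lesssim|I_\pm|$.

Suppose that $\ell_n(v)/|I_+|\to0$ along some sequence of choices of $\theta,n,v$. Let $G_\pm$ extend $h_n^{-1}|_{I_\pm}$, and put
$$r=\sqrt{\ell_n(v)|I_+|}\to0,\qquad \varphi_\pm(w)=\frac{G_\pm(v+rw)-h_n^{-1}(v)}{r}.$$
An interval of combinatorial length at least $2\beta_n$ has length comparable to that of its $h_n^{-1}$-image. Indeed, by (a) both are comparable to their intersection.

Hence, along a subsequence, $\varphi_\pm$ converge on the slit planes $\mathbb C_{\pm(0,\infty)}$ to maps $\psi_\pm$ that preserve $\mathbb H$ and satisfy $|\psi_\pm(x)|\asymp|x|$ for $\pm x>0$.

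By the Julia–Wolff–Carathéodory theorem, $\psi_\pm(Rw)/R\to\lambda_\pm w$ on $\mathbb H$ as $R\to\infty$, with $\lambda_\pm\ge0$. By Vitali's theorem this convergence holds on the slit planes. So $\lambda_\pm>0$.

By Hurwitz's theorem, $\psi_+(\mathbb H)$ and $\psi_-(\mathbb H)$ both contain $iR$ for large $R$. Far along the sequence we therefore have $G_+(w)=G_-(w')$ with $w,w'\in\mathbb H$ and $|w-w'|=O(r)$. This contradicts Lemma 1(b). ∎

**Lemma 3.** *For every $z\in-Z$ we have $\delta(z)\gtrsim|z|$.*

*Proof.* Let $v=h(0)$ and $\Gamma=\Phi(v+i(0,\infty))$. We first show that
$$\delta(z)\gtrsim|z-c_1|\qquad(z\in\Gamma). \tag{3}$$
Let $z=\Phi(w)$ with $w=v+iy$. For $y\ge1$, (3) follows from (1) and $\operatorname{diam}Z\le4$.

Let $y<1$. By Lemma 2(b), $\ell_m(v)\asymp1$ and $\ell_{n+1}(v)\asymp\ell_n(v)$. Since $\ell_n(v)\to0$, there is $n\ge m$ with $\ell_n(v)\asymp y$. Put $\ell=\ell_n(0)$.

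Let $G_\pm$ extend $h^{-1}$ from $I_+=(v,v+1)$ and $I_-=(v-1,v)$. Let $T_\pm\subset I_\pm$ be the second $n$-interval counted from $v$. By Lemma 2(a), $|T_\pm|\asymp y$, and $T_\pm\cup\{w\}$ has bounded hyperbolic diameter in $\mathbb C_{I_\pm}$. Also, $G_\pm(T_\pm)$ has length and distance from $0$ comparable to $\ell$.

Put $u_\pm=G_\pm(w)$. Koebe and the Schwarz–Pick lemma give
$$y|G_\pm'(w)|\asymp\ell,\qquad |u_\pm|\lesssim\ell,\qquad \operatorname{Im}u_\pm\ge y|G_\pm'(w)|\gtrsim\ell .$$
So $u_+$ and $u_-$ are at bounded hyperbolic distance from each other, and at bounded height.

By Lemma 1(b), $\zeta:=\Phi(u_+)=-\Phi(u_-)$. Since $\Phi$ is univalent on disks of diameter at most $1$, Koebe gives $2|\zeta|\lesssim\ell|\Phi'(u_+)|$. Differentiating $\Phi=(\Phi\circ G_+)^2+c_1$, we obtain
$$\delta(z)\asymp y|\Phi'(w)|=2|\zeta|\,|\Phi'(u_+)|\,y|G_+'(w)|\gtrsim|\zeta|^2=|z-c_1|.$$
This proves (3).

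Now let $\zeta$ lie on the curve $\Gamma'=f^{-1}(\Gamma)\cup\{0\}$, and let $z\in-Z$. By (3),
$$|\zeta-z|\,|\zeta+z|=|f(\zeta)-f(z)|\gtrsim|\zeta|^2.$$
Hence $|\zeta-z|\gtrsim|\zeta|$, and so $|\zeta-z|\gtrsim|z|$. The curve $\Gamma'$ separates $Z\setminus\{0\}$ from $-Z\setminus\{0\}$. Every segment from $z$ to $Z$ therefore meets $\Gamma'$, and the lemma follows. ∎

## 3. A parabolic limit

Let $\theta$ still have bounded type. Suppose $q=q_n\ge10$, so that $n>m$, and suppose $a=a_{n+1}\ge5$.

The point $v=h_n(0)$ is a lift of $c_q$. Let $I_-$ and $I_+=(v,v+L)$ be the $n$-gaps ending at $v$, and let $G_\pm$ extend $h_n^{-1}|_{I_\pm}$. Put $\sigma=L|\Phi'(v+iL)|$. By Lemma 2 and (1),
$$4^{-q}\le L\le1,\qquad L^2\lesssim\sigma\lesssim1. \tag{4}$$

Define the rescaled maps
$$g(w)=\frac{G_+(v+Lw)-v}{L},\qquad \gamma(w)=\frac{G_-(v+Lw)-v}{L},$$
$$\Psi(w)=\frac{\Phi(v+Lw)}{\sigma},\qquad F(z)=\frac{f^q(\sigma z)}{\sigma}.$$
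Both $g$ and $\gamma$ are univalent self-maps of $\mathbb H$. The map $g$ is univalent on $\mathbb C_{(0,1)}$ and real on $(0,1)$. On $\mathbb H$ we have
$$F\circ\Psi\circ g=F\circ\Psi\circ\gamma=\Psi,\qquad \Psi\circ\gamma=-\Psi\circ g, \tag{5}$$
$$\Psi\text{ omits }0,\qquad \Psi(w)\ne\Psi(w')\ \text{ if }0<|w-w'|<1. \tag{6}$$

**Lemma 4.** *(a) The triples $(g,\gamma,\Psi)$ form a precompact family for locally uniform convergence, on $\mathbb C_{(0,1)}$ for $g$ and on $\mathbb H$ for $\gamma,\Psi$. All limit maps are nonconstant.*

*(b) There is an absolute $\kappa>0$ such that $|g(x)-x|\ge\kappa$ on $(0,\kappa]\cup[1-\kappa,1)$. The infimum of $|g(x)-x|$ on $(0,1)$ is at most $1/(a-2)$, and is bounded below by a positive number depending only on $a$.*

*Proof.* By Lemma 2, the first three $n$-intervals at either end of $I_\pm$ have length comparable to $L$, and so do their $h_n^{-1}$-images. Applying Koebe to the second interval from $v$ gives (a) for $g$ and $\gamma$.

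By (6), Koebe and $|\Psi'(i)|=1$, the derivative $\Psi'$ is locally uniformly bounded above and below. The relation $\Psi(\gamma(i))=-\Psi(g(i))$ then bounds $\Psi(i)$. This proves (a).

The number $L|g(x)-x|$ is the length of an $n$-interval ending at $v+Lx$. The first assertion of (b) follows. The gap $I_+$ contains $a-2$ consecutive closed $n$-intervals, and it is covered by $a+2$ consecutive ones starting at $v$. With Lemma 2(a), this gives the other two assertions. ∎

**From now on, suppose that Theorem A fails for some $t\in(0,2)$.** Then there are irrationals $\theta_k$ and indices $n=n_k$ such that
$$q=q_n(\theta_k)\to\infty,\qquad a=a_{n+1}(\theta_k)\to\infty,\qquad \operatorname{hypdim}f_{\theta_k}\le t .$$

Fix a large $k$. Approximate $\theta_k$ by numbers of bounded type with the same first $n+1$ partial quotients. By (4) and Lemma 4, along a subsequence the rescaled maps converge to
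$$(\hat g_k,\hat\gamma_k,\hat\Psi_k,\hat F_k).$$
These limits have the following properties.

- They satisfy (5) and, by Hurwitz's theorem, (6). The maps $\hat g_k$ and $\hat\gamma_k$ are univalent.
- The polynomial $\hat F_k$ is linearly conjugate to $f_{\theta_k}^q$.
- The map $\hat g_k$ has no fixed point in $(0,1)$.
- The set $\hat\Psi_k(\mathbb H)$ is unbounded, because the exterior Riemann maps converge to a univalent map fixing $\infty$.

Pass to a subsequence along which $(\hat g_k,\hat\gamma_k,\hat\Psi_k)$ converges. **From now on $(g,\gamma,\Psi)$ denotes this limit.**

By a diagonal choice, it is also the limit of triples $(g_k,\gamma_k,\Psi_k)$ that come from rotation numbers of bounded type, with the same $q$ and $a$. For these, let $f_k(z)=f(\sigma z)/\sigma$, $F_k=f_k^q$ and $Z_k=Z/\sigma$. Section 4 uses only this bounded type sequence. Section 5 returns to the hatted maps.

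By Lemma 4(b), $g\ne\mathrm{id}$ and $g$ has a fixed point $x_*\in(0,1)$. Each $g_k$ has no fixed point in $(0,1)$. By the Schwarz lemma it has at most one in each half-plane, counted with multiplicity, and these are complex conjugates.

By Hurwitz's theorem, $x_*$ is the only fixed point of $g$ and has multiplicity two:
$$g(w)=w+A(w)(w-x_*)^2,\qquad A(x_*)\in\mathbb R\setminus\{0\}. \tag{7}$$
Moreover, for large $k$ both $g_k$ and $\hat g_k$ have a fixed point in $\mathbb H$, and these fixed points tend to $x_*$.

## 4. The key estimate

For integers $s\ge1$ put
$$w_s=x_*+ie^{-s},\qquad z_s=\Psi(g(w_s)),\qquad r_s=e^{-s}|(\Psi\circ g)'(w_s)|,\qquad \varepsilon_s=\frac{r_s}{|z_s|}.$$
Implicit constants may now depend on the limit maps, but not on $s$ or $k$. The phrase "for large $s$ and then large $k$" means for $s\ge s_0$ and $k\ge k_0(s)$.

By Koebe, (1) and (7), for large $s$ and then large $k$,
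$$|z_{s+1}-z_s|\lesssim r_s,\qquad \operatorname{dist}(z_s,Z_k)\asymp r_s. \tag{8}$$

**Proposition 5.** *We have $d_{\mathbb H}(\gamma(w_s),i)=o(s)$. Along some sequence $s\to\infty$, we have $|\gamma'(w_s)|\ge e^{s-o(s)}$.*

We first show that $F_k$ is close to the identity on disks about $z_s$ that are much larger than the distance to $Z_k$.

**Lemma 6.** *After passing to a subsequence in $k$, the following holds for every $R>1$. For large $s$ and then large $k$,*
$$|F_k(z)-z|\le r_s/R\qquad\text{on }B(z_s,Rr_s).$$
*In particular, $\varepsilon_s\to0$.*

*Proof.* **Step 1: an area bound.** We work in the original coordinates. Let $D\subset\mathbb H$ be the open half-disk with diameter $I_+$. For $0\le l\le q$, let $G^{(l)}$ extend $h^{-l}|_{I_+}$, and put $D_l=\Phi(G^{(l)}(D))$. Since $\Phi$ is injective on $D$, the map $f^{q-l}:D_q\to D_l$ is a bijection.

The disk with diameter $I$ is the hyperbolic neighbourhood of $I$ in $\mathbb C_I$ of a radius independent of $I$. By the Schwarz lemma, $G^{(l)}(D)$ therefore lies in the half-disk over $h^{-l}(I_+)$.

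The arcs $\Phi(h^{-l}(I_+))$, $0\le l<q$, have combinatorial length less than $2\beta_{n-1}$, and their initial points are $\beta_{n-1}$-separated. So each point lies in at most two of $D_0,\dots,D_{q-1}$.

Let $\rho_j$ be the hyperbolic metric of $\mathbb C\setminus P_j$. Its total area is $2\pi(j-1)$. For $1\le j\le q$, the map
$$f^j:\mathbb C\setminus f^{-j}(P_{2q})\to\mathbb C\setminus P_{2q}$$
is a covering, and $P_q\subset f^{-j}(P_{2q})$. Hence $\rho_q\le(f^j)^*\rho_{2q}$. It follows that
$$\operatorname{area}_{\rho_q}(D_q)\le\frac1q\sum_{l=0}^{q-1}\operatorname{area}_{\rho_{2q}}(D_l)\le\frac2q\cdot2\pi(2q-1)\le8\pi .$$

Let $\nu_k(w)|dw|$ be the pullback of $\rho_q$ by $\sigma\Psi_k\circ g_k$. The function $\nu_k^2$ is subharmonic, and its integral over the half-disk on $(0,1)$ is at most $8\pi$. For $s\ge s_1$, the disks $B(w_s,e^{-s}/4)$ are disjoint and lie in that half-disk. Thus
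$$\sum_{s\ge s_1}\big(e^{-s}\nu_k(w_s)\big)^2\le128 .$$
Pass to a subsequence in $k$ along which every term converges. Then
$$\lim_{s\to\infty}\ \lim_{k\to\infty}e^{-s}\nu_k(w_s)=0. \tag{9}$$

**Step 2: rescaling.** Suppose the assertion fails for some $R$. Then it fails along a sequence $s\to\infty$, where $k=k(s)$ may be taken as large as we wish. Let $\widetilde F_s$ be $F_k$ written in the coordinate $(z-z_s)/r_s$. If $k(s)$ grows fast enough, two things hold.

First, $\widetilde F_s\to\mathrm{id}$ near $0$. Indeed, $F_k(\Psi_k(g_k(w)))=\Psi_k(w)$, and $|g_k(w)-w|\lesssim e^{-2s}$ on $B(w_s,e^{-s}/2)$. The claim follows from Koebe applied to $\Psi_k$.

Second, by (9), the hyperbolic density of the complement of the critical values of $\widetilde F_s$ tends to $0$ at a sequence of points tending to $0$.

Pass to a subsequence along which the sets of critical values converge in the Hausdorff metric of $\widehat{\mathbb C}$. The limit contains at most one finite point. Otherwise, comparison with a twice punctured plane would bound the density from below. Choose $b\in\mathbb C$ so that the limit lies in $\{b,\infty\}$.

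Let $\Omega$ be the set of points of $\mathbb C\setminus\{b\}$ near which $\widetilde F_s\to\mathrm{id}$ uniformly. It is open and nonempty. Let $\Delta\Subset\mathbb C\setminus\{b\}$ be a disk meeting $\Omega$. Near a point of $\Delta\cap\Omega$ there are inverse branches of $\widetilde F_s$ converging to the identity. For large $s$ they extend univalently to $\Delta$. By Koebe and Vitali's theorem, they converge to the identity on $\Delta$. Hence $\Delta\subset\Omega$.

Thus $\Omega=\mathbb C\setminus\{b\}$. The $\widetilde F_s$ are polynomials, so by the maximum principle $\widetilde F_s\to\mathrm{id}$ locally uniformly on $\mathbb C$. This is a contradiction.

Finally, $F_k'(0)=0$. For $R>2$, Cauchy's estimate therefore shows that $0\notin B(z_s,Rr_s/2)$ for large $s$. So $\varepsilon_s\to0$. ∎

**Lemma 7.** *There is no $\tau>0$ such that $\varepsilon_s\le e^{-\tau s}$ for all large $s$.*

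*Proof.* Suppose such a $\tau$ exists. We will find a cluster of fixed points of $F_k$ that violates the holomorphic index formula.

**Step 1: the cluster.** By (8), $|z_{s+1}/z_s-1|\lesssim\varepsilon_s$. So $z_s$ converges to some $z_\infty\in\mathbb C$, and $r_s=O(e^{-\tau s})$.

By maximizing $r_se^{\tau s/2}$ over tails, we find infinitely many $s$ such that $r_{s'}\le e^{-\tau(s'-s)/2}r_s$ for all $s'\ge s$. For these $s$, (8) gives
$$|z_s-z_\infty|\le C_\tau r_s .$$

Apply Lemma 6 at one large such $s$. It shows that the $F_k$ are uniformly bounded on a disk $U$ centred at $z_\infty$. Pass to a subsequence with $F_k\to F_\infty$ on $U$. Applying Lemma 6 along all such $s$ gives
$$\sup_{B(z_\infty,r_s)}|F_\infty-\mathrm{id}|=o(r_s).$$
Hence $F_\infty(z_\infty)=z_\infty$ and $F_\infty'(z_\infty)=1$. Also $F_\infty\neq\mathrm{id}$, because (5), (6) and (7) give $F_\infty(z_s)=\Psi(w_s)\ne z_s$ for large $s$.

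Shrink $U$ so that the convergence holds near $\overline U$, the point $z_\infty$ is the only fixed point of $F_\infty$ in $\overline U$, and $F_k$ is univalent on $U$ for large $k$. Then, for large $k$:

- $F_k$ has a fixed number $\mu\ge2$ of fixed points in $U$, counted with multiplicity. They tend to $z_\infty$, and their multipliers tend to $1$.
- For $0\le j<q$, the map $f_k^j$ is univalent on $U$ and omits $0$.

By (8), we also have $\operatorname{dist}(z_\infty,Z_k)\to0$.

**Step 2: for large $k$, none of these fixed points lies in $Z_k$.** The only fixed point of $F_k$ in $Z_k$ is the centre $\alpha_k=\alpha/\sigma$, and it is simple. Suppose it lies in $U$ for infinitely many $k$. Let $x_k\in U$ be another fixed point. By Koebe,
$$f_k^j(x_k)-\alpha_k=e^{2\pi ij\theta}(x_k-\alpha_k)(1+o(1)),$$
uniformly in $0\le j<q$. Here $\theta$ is the rotation number of $f_k$.

All the points $f_k^j(x_k)$ are thus fixed points of $F_k$ in $U$. The angles $j\theta$ are $2/q$-dense and $q\to\infty$, so the number of distinct such points tends to infinity. This contradicts the bound $\mu$.

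**Step 3: each of them comes from an $n$-gap.** For an $n$-gap $I$, let $G_I$ extend $h_n^{-1}|_I$. We claim that, for large $k$, each fixed point $x\in U$ of $F_k$ satisfies $\sigma x=\Phi(w)$ for a fixed point $w\in\mathbb H$ of some $G_I$.

Let $\xi$ be a point of $Z_k$ nearest to $x$, and let $e=[x,\xi]$. Let $e'=(F_k|_U)^{-1}(e)$, an arc from $x$ to some point $\xi'$. Both arcs shrink to $z_\infty$ as $k\to\infty$.

We show that $\xi'\in Z_k$. If not, since $F_k(\xi')\in Z_k$, there is $j<q$ with $f_k^j(\xi')\in-Z_k$. Since $f_k^j(\xi)\in Z_k$, Lemma 3 gives
$$|f_k^j(\xi)-f_k^j(\xi')|\gtrsim|f_k^j(\xi')| .$$
But $f_k^j$ is univalent on $U$ and omits $0$. So Koebe gives $f_k^j(\xi)/f_k^j(\xi')\to1$ uniformly in $j$. This is a contradiction for large $k$.

Thus $\xi'$ is the preimage of $\xi$ in $Z_k$. It is not a critical point of $F_k$, so $\sigma\xi\notin P_q$. Lift $\sigma e$ by $\Phi$ to an arc from some $w\in\mathbb H$ to a point $y$ of some $n$-gap $I$. By uniqueness of path lifting, the $G_I$-image of this arc is a lift of $\sigma e'$. It joins $G_I(w)$ to $h_n^{-1}(y)$.

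Both $w$ and $G_I(w)$ project to $\sigma x$, so $G_I(w)-w\in\mathbb Z$. By (4) and Beurling's estimate, the diameters of both lifted arcs tend to $0$. By Lemma 2(a), $|h_n^{-1}(y)-y|\le16/17$. Hence $G_I(w)=w$, which proves the claim. It follows that $F_k'(x)=1/G_I'(w)$.

**Step 4: all these multipliers are equal.** In the combinatorial coordinate, $c_j$ has position $j\theta$, and
$$|j\theta-jp_n/q|\le\beta_n\le\frac1{aq}\qquad(|j|\le q).$$
So the endpoints of each $n$-gap are within $1/(aq)$ of consecutive points of $\frac1q\mathbb Z$.

Take $y_0\in I_+$ with combinatorial coordinate in $\frac1q(\mathbb Z+\frac12)$. Then $h_n^{-1}(y_0)\in I_+$. Since $p_n$ and $q$ are coprime, for every $n$-gap $I$ there are $l\in\{0,\dots,q-1\}$ and a lift $\eta$ of $(f|_{\partial Z})^{-l}$ with $\eta(y_0)\in I$.

Let $H$ be the univalent extension of $\eta|_{I_+}$. The identity $H\circ G_+=G_I\circ H$ holds on a real neighbourhood of $y_0$, and hence on $\mathbb H$.

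The map $G_+$ has a fixed point in $\mathbb H$. Let $\lambda_k$ be its multiplier. Then $G_I$ has a fixed point in $\mathbb H$ with the same multiplier. Since $G_I\ne\mathrm{id}$, the Schwarz lemma shows that this fixed point is unique and that $\lambda_k\ne1$.

By Step 3, the $\mu$ fixed points of $F_k$ in $U$ are therefore simple and have the same multiplier $1/\lambda_k$, which tends to $1$. Consequently
$$\frac1{2\pi i}\oint_{\partial U}\frac{dz}{z-F_k(z)}=\frac{\mu}{1-1/\lambda_k}\longrightarrow\infty .$$
But the left side converges to the corresponding finite integral for $F_\infty$. This contradiction proves the lemma. ∎

*Proof of Proposition 5.* Let $u_s=\gamma(w_s)$. By (5),
$$\Psi(u_s)=-z_s,\qquad r_s=e^{-s}|\gamma'(w_s)|\,|\Psi'(u_s)| .$$
Take large $s$ and then large $k$. By (8) and Lemma 6, the point $-z_s$ is within $O(r_s)=o(|z_s|)$ of $-Z_k$. Lemma 3 and the fact that $0\in Z_k$ give
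$$\operatorname{dist}(-z_s,Z_k)\asymp|z_s| .$$

The points $\sigma\Psi_k(\gamma_k(w_s))=-\sigma\Psi_k(g_k(w_s))$ are uniformly bounded. By (1), their $\Phi$-lifts have bounded height. Applying (1) again and letting $k\to\infty$, we get $\operatorname{Im}u_s\,|\Psi'(u_s)|\asymp|z_s|$. Therefore
$$e^{-s}|\gamma'(w_s)|\asymp\varepsilon_s\operatorname{Im}u_s . \tag{10}$$

By Koebe, $|u_{s+1}-u_s|\lesssim\varepsilon_s\operatorname{Im}u_s$. Since $\varepsilon_s\to0$, we get $d_{\mathbb H}(u_{s+1},u_s)\to0$. So $d_{\mathbb H}(u_s,i)=o(s)$, and in particular $\operatorname{Im}u_s\ge e^{-o(s)}$.

By Lemma 7, $\varepsilon_s\ge e^{-o(s)}$ along some sequence. The second assertion now follows from (10). ∎

## 5. Proof of Theorem A

We return to the hatted maps, which belong to $f_{\theta_k}$ itself. Put
$$B_s=B(w_s,e^{-s}/2),\qquad B_s'=B(w_s,e^{-s}/4).$$

**Lemma 8.** *For large $s$ and then large $k$, the number of $j\ge1$ with $\hat g_k^{\,j}(i)\in B_s'$ is $\gtrsim e^{2s}$.*

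*Proof.* Let $p=x_k+iy_k\to x_*$ be the fixed point of $\hat g_k$ in $\mathbb H$.

The map $\hat g_k$ is not an automorphism of $\mathbb H$. Otherwise it would be elliptic, and by (5) every point of the unbounded set $\hat\Psi_k(\mathbb H)$ would have a bounded $\hat F_k$-orbit. By the Schwarz lemma, the orbit of $i$ therefore converges to $p$. By injectivity, it never hits $p$.

Use the coordinate
$$\zeta=\frac1{2iy_k}\log\frac{w-p}{w-\bar p},\qquad w=x_k-y_k\cot(y_k\zeta).$$
It identifies $\mathbb H\setminus\{p\}$ with the half-cylinder $\mathbb H/(\pi/y_k)\mathbb Z$. Call $Y=\operatorname{Im}\zeta$ the *level* of $w$. The level of $i$ is bounded in $k$, and the levels along its orbit increase to infinity. Moreover,
$$|w-p|\le\frac{2y_k}{e^{2y_kY}-1}\le\frac1Y. \tag{11}$$

Near $x_*$ write $\hat g_k(w)=w+A_k(w)(w-p)(w-\bar p)$. Here $A_k$ is real on the real axis, and $A_k\to A$ with $A$ as in (7). In the new coordinate, $\hat g_k$ acts by $\zeta\mapsto\zeta+b_k(w)$, where
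$$b_k(w)=\frac1{2iy_k}\log\frac{1+(w-\bar p)A_k(w)}{1+(w-p)A_k(w)}\ \longrightarrow\ \frac{A(w)}{1+(w-x_*)A(w)} .$$
The function $b_k$ is holomorphic near $x_*$ and real on the real axis. So there is a fixed disk $V$ about $x_*$ such that, for large $k$ and $w\in V\cap\mathbb H$,
$$|b_k(w)-A(x_*)|\le\tfrac12|A(x_*)|,\qquad |\operatorname{Im}b_k(w)|\lesssim\operatorname{Im}w. \tag{12}$$

Put $R=e^s$. The set $\hat g_k(V)$ contains a fixed neighbourhood of $x_*$, and $\hat g_k$ is injective. By (11), for large $s$ and $k$, every orbit point of level at least $R$ lies in $V$, and so does its predecessor. Hence the orbit enters the band
$$R\le Y\le1.1R$$
at level $R+O(1)$. In this band, by (12), each step moves $\operatorname{Re}\zeta$ in a fixed direction by an amount comparable to $1$.

As a function of $\zeta\in\mathbb H$, the quantity $\operatorname{Im}w$ is positive, harmonic and periodic, with limit $y_k$ at $i\infty$. By (12) and Harnack's inequality, the level gained during at most one turn around the cylinder within the band is
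$$\lesssim\int_0^{\pi/y_k}\operatorname{Im}w(x+iR)\,dx=\frac{\pi}{y_k}\cdot y_k=\pi .$$
The orbit eventually leaves the band, so it makes $\gtrsim R$ full turns in it.

For large $k$ we have $\pi/y_k>R$. Each full turn then contributes $\gtrsim R$ points to the box
$$|\operatorname{Re}\zeta|\le R/10,\qquad R\le Y\le1.1R .$$
On this box, $w\to x_*-1/\zeta$ uniformly as $k\to\infty$, and $|1/\zeta+i/R|\le\sqrt2/(10R)$. So for large $k$ all these points lie in $B_s'$. ∎

### The returning branches

Let $s$ be large and in the sequence given by Proposition 5, and then let $k$ be large. Choose a finite set $\mathcal N$ of $\gtrsim e^{2s}$ indices from Lemma 8. For $j\in\mathcal N$ put
$$\varphi_j=\hat g_k^{\,j}\circ\hat\gamma_k .$$

The map $\hat g_k^{\,j}$ is univalent on $\mathbb H$, and $\hat g_k(i)\to g(i)\ne i$. So Koebe and (7) give
$$|(\hat g_k^{\,j})'(i)|\asymp|\hat g_k^{\,j+1}(i)-\hat g_k^{\,j}(i)|\asymp e^{-2s}. \tag{13}$$

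For any univalent $\varphi$ on $\mathbb H$ and any $w$ with $d_{\mathbb H}(w,i)\le T$, Koebe gives
$$|\varphi'(w)|\ge e^{-3T}|\varphi'(i)|,\qquad |\varphi(w)-\varphi(i)|\le e^{2T}|\varphi'(i)|. \tag{14}$$

By Proposition 5, the Schwarz lemma and Koebe, the set $\hat\gamma_k(B_s)$ lies within hyperbolic distance $o(s)$ of $i$, and $|\hat\gamma_k'|\ge e^{s-o(s)}$ on $B_s$.

By (13) and (14), $\varphi_j(B_s)$ lies within distance $e^{-2s+o(s)}$ of $B_s'$. Hence $\varphi_j(B_s)\Subset B_s$. The same estimates give $|\varphi_j'|\ge e^{-s-o(s)}$ on $B_s$. Therefore
$$\sum_{j\in\mathcal N}\inf_{B_s}|\varphi_j'|^t\ge e^{(2-t)s-o(s)}\ge2. \tag{15}$$
Fix $s$ and $k$ for which these statements hold.

### The repeller

We first check that two different words $W,W'$ of the same length $l$ in the letters $\hat g_k,\hat\gamma_k$ map $B_s$ to disjoint sets.

Suppose $W(w)=W'(w')$ with $w,w'\in B_s$. Applying $\hat F_k^{\,l}\circ\hat\Psi_k$ and using (5) and (6), we get $w=w'$. Consider the rightmost position at which the words differ, and let $l'$ be the number of letters to its left. By (5),
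$$\hat F_k^{\,l'}(\hat\Psi_k(W(w)))=-\hat F_k^{\,l'}(\hat\Psi_k(W'(w))).$$
So this common value is $0$. But it is a value of $\hat\Psi_k$, contradicting (6).

Distinct sequences $(j_1,\dots,j_M)\in\mathcal N^M$ give distinct words $\varphi_{j_1}\circ\dots\circ\varphi_{j_M}$. Their lengths are at most $M(1+\max\mathcal N)$. By (15) and the pigeonhole principle, for large $M$ there is a family $\mathcal W$ of such words, all of one length $l$, with
$$\sum_{W\in\mathcal W}\inf_{B_s}|W'|^t\ge\frac{2^M}{M(1+\max\mathcal N)}>1 .$$

The maps in $\mathcal W$ send $B_s$ univalently onto pairwise disjoint, relatively compact subsets of $B_s$. By Bowen's formula, the limit set $\Lambda$ of this finite conformal iterated function system has dimension greater than $t$.

The map $\hat\Psi_k$ is univalent on $B_s$, and by (5) it conjugates the maps in $\mathcal W$ to inverse branches of $\hat F_k^{\,l}$. So $\hat\Psi_k(\Lambda)$ is an expanding invariant set for $\hat F_k^{\,l}$. Undoing the linear conjugacy and taking the union of finitely many forward images, we obtain an expanding invariant set for $f_{\theta_k}$ of dimension greater than $t$.

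This contradicts $\operatorname{hypdim}f_{\theta_k}\le t$. Theorem A is proved. ∎

## 6. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Theorem A gives (1)⇒(2), since $q_n\to\infty$. Hyperbolic dimension is lower semicontinuous and is at most $d\le2$, so (2) implies both (3) and (4). The implication (3)⇒(1) follows from [ADU] and [M1]. Finally, numbers of unbounded type are dense and satisfy (3), so (4)⇒(3). ∎

*Proof of Corollary C.* Let the cycle have period $p$ and rotation number $\theta$. By the Douady–Hubbard theory of tuning and straightening [DH], the $p$-th iterate of $z^2+c_0$ has a quadratic-like restriction that is quasiconformally conjugate to $f_\theta$ near its filled Julia set. The rotation number is preserved by the conjugacy [Na].

The conjugacy carries expanding invariant sets to expanding invariant sets. Indeed, expansion is equivalent to the topological condition that small neighbourhoods pull back univalently along the set, with diameters tending uniformly to zero.

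By Astala's theorem [As], a $K$-quasiconformal map $\phi$ satisfies
$$\frac1{\dim_H\phi(X)}-\frac12\le K\Big(\frac1{\dim_HX}-\frac12\Big)$$
for compact sets $X$ of positive dimension. So Theorem B implies that $z^2+c_0$ has hyperbolic dimension $2$. Lower semicontinuity gives $d(c)\to2$ as $c\to c_0$.

By Siegel's linearization theorem, a Cremer cycle has a rotation number of unbounded type. Almost every real number also has unbounded type. ∎
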